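\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BC}{\mathbb C}
\newcommand{\BR}{\mathbb R}
\newcommand{\rk}{\mathbf R}
\newcommand{\Rmax}{\mathbf R_{\max}}
\newcommand{\ot}{\otimes}
\newcommand{\otc}{\otimes\cdots\otimes}
\newcommand{\tO}{\widetilde O}

\title[Maximum ranks of tensors]{Maximum ranks of tensors of every order,
up to a sublinear error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the maximum rank of real or complex tensors of any order $k\ge3$
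with sides comparable to $n$. It equals the parameter count, with an error of
at most $n^{1/(k-1)}$ times a power of $\log n$. For
$n\times\cdots\times n$ tensors this gives all $k-1$ nonconstant terms of the
maximum rank.
\end{abstract}

\maketitle

\section{Introduction}

How many decomposable tensors are needed to express the worst tensor of a given
format? Let $\F$ be $\BR$ or $\BC$, and write $\Rmax(a_1,\dots,a_k)$ for the
maximum rank in $\F^{a_1}\otc\F^{a_k}$. Counting parameters bounds it below by
\[
 \rho=\frac{a_1\cdots a_k}{D},\qquad\text{where }D=1+\sum_{i=1}^k(a_i-1).
\]
Upper bounds are harder, because special tensors can have larger rank than
general ones. For $(\BC^n)^{\ot k}$, Buczy\'nski and Landsberg \cite{BL} used
ranks of linear subspaces to obtain a bound of the form $n^{k-1}-O(n)$, which is
about $k\rho$. Blekherman and Teitler \cite{BT} proved that the maximum rank is
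at most twice the generic rank, which gives about $2\rho$. For $k=3$ there is the
classical bound $n(n+1)/2$, see \cite{AS}. The closest earlier work is that of
Buczy\'nski and Micha{\l}ek \cite{BM}, who obtain $\rho+O(n^{3/2})$ for three-way
tensors with sides proportional to $n$. We treat every order and make the error
sublinear.

\begin{theorem}\label{main}
Fix $k\ge3$ and $\lambda\ge1$. There is a constant $\kappa$ such that, for all
$n\ge3$ and all $a_1,\dots,a_k$ between $n$ and $\lambda n$, over $\BR$ and over
$\BC$,
\[
 \rho\ \le\ \Rmax(a_1,\dots,a_k)\ \le\ \rho+\kappa\, n^{1/(k-1)}(\log n)^\kappa .
\]
\end{theorem}

In particular, the maximum rank in $(\F^n)^{\ot k}$ is
\[
 \sum_{j=0}^{k-2}\frac{(k-1)^j}{k^{j+1}}\,n^{k-1-j}
 +O\bigl(n^{1/(k-1)}(\log n)^\kappa\bigr).
\]
For example, for $k=4$ it is
$\frac14n^3+\frac3{16}n^2+\frac9{64}n+O(n^{1/3}(\log n)^\kappa)$.
The generic complex rank, which is the maximum border rank, lies between $\rho$
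and $\Rmax$. So the theorem also bounds the gap between maximum rank and maximum
border rank. For comparison, the general estimate of \cite{BC} for the generic
rank alone is $\rho+D$; see \cite{St,Li,AOP} for exact values in particular
formats. We do not claim that our error term is optimal, and we do not decide
when the maximum and generic ranks coincide.

\subsection{Definitions}
Let $A_1,\dots,A_k$ be $\F$-vector spaces of dimensions
$a_1,\dots,a_k\in[n,\lambda n]$, let $V=A_1\otc A_k$, and put $\nu=n^{1/(k-1)}$.
The rank of a tensor $T$ is denoted $\rk(T)$. Implied constants depend only on
$k$ and $\lambda$, and $n$ is assumed large. We write $\tO(g)$ for
$O(g(\log n)^{O(1)})$, and $g\asymp g'$ when $g=O(g')$ and $g'=O(g)$.

A \emph{point} is a tuple $(v_1,\dots,v_k)$ with $v_i\in A_i$; zero vectors are
allowed. A \emph{configuration} $Z$ is a finite family of points, and $|Z|$ is
their number. Summing over the points of $Z$, put
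\[
 \Sigma(Z)=\sum v_1\otc v_k,\qquad
 U_i(Z)=\sum v_1\otc A_i\otc v_k,
\]
and let $U(Z)=U_1(Z)+\dots+U_k(Z)$. This is the image of the differential of
$\Sigma$ at $Z$.

The \emph{cross} of subspaces $A_i^0\subset A_i$ is
$X=\sum_iA_1^0\otc A_i\otc A_k^0$. If $\dim A_i^0=m_i$, then
\begin{equation}\label{dimcross}
 \dim X=\prod_jm_j+\sum_i(a_i-m_i)\prod_{j\ne i}m_j .
\end{equation}
The cross has \emph{size} $m$ if every $m_i$ equals $m$.

\subsection{Overview}
The bound of \cite{BM} comes from a configuration with $\Sigma(Z)=0$ and
$U(Z)=V$. In \S\ref{criteria} we show that this criterion loses at least $n$
terms, and we generalize it so that the tensor to be decomposed can play a role.
In \S\ref{bound} we state three propositions and deduce Theorem~\ref{main}. In
\S\ref{construction} we construct a configuration with almost no redundant
tangent directions whose sum can be computed in $\tO(n)$ steps. In
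\S\ref{transfer} we cancel this sum by further points, whose tangent directions
are also almost all useful. The argument that requires algebraic geometry is
postponed to \S\ref{fibres}.

\section{Generalizations of the regular cancellation criterion}\label{criteria}

\begin{lemma}\label{absorb}
Let $L\subset V$ be a subspace, and let $Z,Z'$ be configurations with
$L+U(Z)+U(Z')=V$. Suppose $T-\Sigma(Z')\in L+U(Z)$. Then for every small
$\epsilon\ne0$ there is a configuration $Z''$ of $|Z|+|Z'|$ points with
\[
 \Sigma(Z'')\equiv\Sigma(Z)+\epsilon T \pmod L,\qquad L+U(Z'')=V.
\]
\end{lemma}

\begin{proof}
Configurations of a given length form a vector space. The map
\[
 \Psi(\epsilon,\zeta,W)
 =\epsilon^{-1}\bigl(\Sigma(Z+\epsilon\zeta)-\Sigma(Z)\bigr)+\Sigma(W)\ \in V/L
\]
is polynomial, and $\Psi(0,\zeta,W)=d\Sigma_Z(\zeta)+\Sigma(W)$. By hypothesis
$\Psi(0,\zeta_0,Z')=T$ for some $\zeta_0$, and the differential in $(\zeta,W)$ is
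surjective there. The implicit function theorem gives solutions of
$\Psi(\epsilon,\zeta,W)=T$ tending to $(\zeta_0,Z')$ as $\epsilon\to0$. Let $Z''$
consist of $Z+\epsilon\zeta$ and of $W$ with all first vectors multiplied by
$\epsilon$. This rescaling does not change $U(W)$, and spanning is an open
condition.
\end{proof}

Taking $L=0$ and $Z'$ empty recovers the criterion of \cite[Lemma~2.1]{BM} for
tensors:

\begin{corollary}\label{zero}
If $\Sigma(Z)=0$ and $U(Z)=V$, then every tensor in $V$ has rank at most $|Z|$.
\end{corollary}

\begin{remark}
In $(\F^n)^{\ot k}$, such a $Z$ has at least $\rho+n$ points. Indeed, write
$U_i(Z)=A_i\ot F_i$ and let $f=\max_i\dim F_i$. Each $U_i(Z)$ contains the span of
the summands of $\Sigma(Z)$, which has dimension at least $f$. Hence
$n^k\le knf-(k-1)f$, that is, $f\ge\rho$. If the $i$-th vectors span $A_i$ for all
$i$, then $\Sigma(Z)=0$ gives $n$ independent relations among the generators of
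each $F_i$, so $|Z|\ge f+n$. Otherwise $U(Z)=V$ forces $|Z|\ge f=n^{k-1}$. Thus
Corollary~\ref{zero} cannot give Theorem~\ref{main}.
\end{remark}

\begin{proposition}\label{chain}
Let $Z_0,\dots,Z_h$, $h\ge1$, be configurations with $\sum_jU(Z_j)=V$,
$\Sigma(Z_0)=0$, and
\[
 \Sigma(Z_j)\in U(Z_0)+\dots+U(Z_{j-1})\qquad(2\le j\le h).
\]
Then $\Sigma(Z_1)$ has a neighbourhood $\Omega$ such that every tensor in
$\Omega+U(Z_0)$ has rank at most $\sum_j|Z_j|$.
\end{proposition}

\begin{proof}
If $h\ge2$, apply Lemma~\ref{absorb} to $Z_{h-1},Z_h$ with $T=0$ and
$L=\sum_{j\le h-2}U(Z_j)$. It replaces them by one configuration whose sum is
congruent to $\Sigma(Z_{h-1})$ modulo $L$. The hypotheses are preserved, as is the
class of $\Sigma(Z_1)$ modulo $U(Z_0)$. So we may assume $h=1$.

Now $W\mapsto\Sigma(W)\bmod U(Z_0)$ is a submersion at $Z_1$. For small $\Omega$,
each $T\in\Omega+U(Z_0)$ is therefore congruent to some $\Sigma(W)$ with
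$|W|=|Z_1|$ and $U(Z_0)+U(W)=V$. Lemma~\ref{absorb}, applied to $Z_0,W$ with
$L=0$, decomposes $\epsilon T$.
\end{proof}

The next lemma is a version of \cite[Lemma~3.1]{BM} for $k$ factors.

\begin{lemma}\label{cross}
For a cross $X$ of size $m$ there is a configuration $Z$ in
$A_1^0\times\dots\times A_k^0$ with $\Sigma(Z)=0$, $U(Z)=X$ and
$|Z|\le m^{k-1}+km$.
\end{lemma}

\begin{proof}
Take bases $(e_{i,t})_{t\in\BZ/m}$ of the $A_i^0$, and the points
$(e_{1,t_1},\dots,e_{k,t_k})$ with $t_k=t_1+\dots+t_{k-1}$. Any $k-1$ of the
indices can be prescribed, so these points give $U=X$. Their sum is the tensor of
multiplication of $k-1$ polynomials of degree less than $m$, modulo $x^m-1$. By
evaluation and interpolation it has rank at most $km$. Append a decomposition of
its negative.
\end{proof}

\section{The upper bound for the maximum rank}\label{bound}

\begin{definition}
Fix a basis of each $A_i$. A tensor $S\in V$ has \emph{cost} at most $N$ if there
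is a list of at most $N$ vectors in each $A_i$ with the following properties.
Each list begins with the basis, each later entry is a linear combination of two
earlier ones, and $S$ is a linear combination of at most $N$ tensor products of
listed vectors.
\end{definition}

\begin{proposition}\label{cheap}
There is $N=\tO(n)$ with the following property. For any bases of the $A_i$ and
any even $m$ with $n\le m^{k-1}\le n^{5/4}$, there are a cross $X$ of size $m$ and
a configuration $Z$ such that $\Sigma(Z)$ has cost at most $N$ and
\[
 U(Z)+X=V,\qquad |Z|+m^{k-1}\le\rho+O(m^k/n).
\]
\end{proposition}

Proposition~\ref{cheap} is proved in \S\ref{construction}. It matters that $N$
does not depend on $m$.

\begin{corollary}\label{crude}
$\Rmax(a_1,\dots,a_k)\le\rho+\tO(n)$.
\end{corollary}

\begin{proof}
Take $m=O(\nu)$. Adjoin to $Z$ a decomposition of $-\Sigma(Z)$ with at most $N$
terms and the configuration of Lemma~\ref{cross}. Then apply
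Corollary~\ref{zero}.
\end{proof}

To go further we use the tensor itself. Let $T\in V$, and choose covectors
$\alpha_{i,1},\dots,\alpha_{i,\mu}\in A_i^*$ for each $i$. For
$h=(h_j)_{j\ne i}\in\{1,\dots,\mu\}^{k-1}$, the \emph{fibre} $T_i(h)\in A_i$ is the
contraction of $T$ with the covectors $\alpha_{j,h_j}$, $j\ne i$.

\begin{proposition}\label{cancel}
There is a constant $K=K(k)\ge1$ with the following property. Suppose that, for
each $i$, all but at most $\mu$ basis vectors of $A_i$ occur among the fibres
$T_i(h)$. Suppose that $U(Z)+X=V$, where $\Sigma(Z)$ has cost at most $N$ and $X$
is a cross of even size $m$. If $N\ge\mu^{k-1}$ and $m^{k-1}\ge KN$, then
\[
 \rk(T)\le|Z|+m^{k-1}+O(m).
\]
\end{proposition}

\begin{proposition}\label{span}
There is $\mu=O(\nu)$ such that, whenever $\rk(T)>\rho$ and the covectors are
general, the fibres $T_i(h)$ span a subspace of codimension at most $\mu$ in
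$A_i$, for every $i$.
\end{proposition}

These are proved in \S\ref{transfer} and \S\ref{fibres}, respectively.

\begin{proof}[Proof of Theorem~\ref{main}]
The cone of decomposable complex tensors has dimension $D$. For $r<\rho$, the
tensors of rank at most $r$ therefore lie in a proper subvariety, which cannot
contain all real tensors. This is the lower bound.

Let $\rk(T)>\rho$, and choose covectors as in Proposition~\ref{span}. In each
$A_i$, extend a maximal independent set of fibres to a basis. Take $N=\tO(n)$ from
Proposition~\ref{cheap}, enlarged so that $N\ge\max(n,\mu^{k-1})$. Let $m$ be the
least even integer with $m^{k-1}\ge KN$. Then $m=\tO(\nu)$, and
Propositions~\ref{cheap} and~\ref{cancel} give
\[
 \rk(T)\le\rho+O(m^k/n+m)=\rho+\tO(\nu).
\]
The finitely many formats with small $n$ are covered by enlarging $\kappa$.
\end{proof}

\begin{remark}
The exponent $1/(k-1)$ appears because $\mu^{k-1}$ fibres must nearly span $A_i$.
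The same scale, and the same cross-shaped subspaces, occur in the work of Derksen,
Makam and Zuiddam on generic subrank \cite{DMZ}.
\end{remark}

\section{Spanning configurations whose sum has small cost}\label{construction}

We use the splitting and specialization method of \cite{St,Li,AOP}. The new
requirement is that all specializations take place in a family of configurations
whose sums have cost $\tO(n)$. Throughout this section, bases and $m$ are fixed as
in Proposition~\ref{cheap}; note that $m\le n^{5/8}$. No implied constant depends
on $m$.

\subsection{Dissections into boxes}
A \emph{box} in $\BZ^p$, $p\le k$, is a product of intervals of length $O(n)$. A
\emph{region} is a disjoint union of $\tO(1)$ boxes. Using lexicographic initial
segments, a region can be split into two regions of any prescribed sizes. A
\emph{slide} is a bijection between regions that is a translation on each box of
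some partition into $\tO(1)$ boxes. Inverses of slides, and compositions of
boundedly many slides, are slides. The following lemma is in the spirit of
Kenyon's tilings of rectangles by logarithmically many squares \cite{Ke}.

\begin{lemma}\label{slide}
If $P,Q\subset\BZ^p$ are regions with $|P|=|Q|\asymp n^p$, there is a slide from
$P$ to $Q$.
\end{lemma}

\begin{proof}
Let $L=2^\ell\le n$. Cut each side of each box into intervals of length $L$ and at
most $\ell$ shorter intervals whose lengths are powers of two. The number of
resulting pieces that are not cubes of side $L$ is $\tO((n/L)^{p-1})$, while the
total volume is that of $\asymp(n/L)^p$ such cubes. So we can choose $L$ with
$n/L=\tO(1)$ such that, in both regions, there are $p\ell$ cubes for every other
piece.

Fix \emph{standard} boxes $S_0,\dots,S_{p\ell}$, where $S_0$ is a single cell,
$S_{v+1}$ is a union of two disjoint translates of $S_v$, and $S_{p\ell}$ is the
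cube. A piece $R$ of volume $2^v$ is joined to $S_v$ by a sequence of boxes
$R=R_0,R_1,\dots,R_h=S_v$ with sides at most $L$, where $h\le p\ell$ and each step
halves one side and doubles another. Each step is a dissection with two pieces.
Reserve $h$ cubes for $R$, and mark a copy of $R_j$ in a corner of the $j$-th. Move
$R$ onto the marked $R_1$, the marked $R_1$ onto the marked $R_2$, and so on, and
move the marked $R_h$ outside. This turns $R$ and its cubes into $S_v$ and the same
cubes, using $O(\ell)$ pieces.

Hence $P$ and $Q$ slide onto unions of $\tO(1)$ standard boxes. List the boxes of
each union by decreasing volume, and represent them by consecutive subintervals of
$[0,|P|)$. These intervals are dyadic, so any two are nested or disjoint. Halving
an interval corresponds to cutting $S_{v+1}$ into two copies of $S_v$. The common
refinement of the two partitions thus gives a slide between the two unions.
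\end{proof}

\subsection{Tame configurations}
Let $1\le j\le k-2$, and let $P\subset\BZ^{k-j}$ be a region, with coordinates
labelled $x_j,\dots,x_{k-1}$. A vector-valued function on $P$ is \emph{elementary
of type $i$} if it vanishes outside a box and on that box has the form
\[
 \eta_j(x_j)\cdots\eta_{k-1}(x_{k-1})\,e(x_i),
\]
where the $\eta$'s are scalar functions and the values of $e$ are basis vectors. A
configuration $(v_j,\dots,v_k)$ for $A_j\otc A_k$, indexed by $P$, is \emph{tame}
if each $v_i$ is a sum of $\tO(1)$ elementary functions, all of type $i$ when
$i<k$. For $v_k$ any types are allowed.

Tameness is preserved by slides, by linear combinations of boundedly many
configurations, and by multiplication by a scalar function of one coordinate.

\begin{lemma}\label{cost}
If $Z$ is a tame configuration for $V$, then $\Sigma(Z)$ has cost $\tO(n)$.
\end{lemma}

\begin{proof}
Expand $\Sigma(Z)$ into $\tO(1)$ sums, each over a box, of products of elementary
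functions. Suppose that in one of them the last factor has type $i$. Summing over
all coordinates except $x_i$ gives
\[
 \sum_{x_i}\eta(x_i)\,w_1\otc w_{i-1}\ot e(x_i)\ot w_{i+1}\otc w_{k-1}\ot e'(x_i),
\]
where the $w$'s do not depend on $x_i$. Each $w$ is obtained from the basis in
$O(n)$ steps, and the sum has $O(n)$ terms.
\end{proof}

A \emph{grid} is a family of decomposable tensors which is a disjoint union of
$\tO(1)$ product families. Here a product family consists of all tensor products
formed from given lists of $O(n)$ vectors, one list in each factor, each listed
vector being a sum of at most two basis vectors. We index a grid in
$A_{j+1}\otc A_k$ by a region in $\BZ^{k-j}$: the coordinate $x_i$ enumerates the
list in $A_i$ for $j<i<k$, and $x_j$ enumerates the list in $A_k$. With this
indexing, the factors of a grid satisfy the conditions imposed above on
$v_{j+1},\dots,v_k$.

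\subsection{Filling one slab at a time}
Order the factors so that $a_1\ge\dots\ge a_k$. Put $c=a_{k-1}$, $b=a_k$ and
$B=A_k$. Let $C\subset A_{k-1}$ be spanned by $d$ basis vectors, where
$c/3\le d\le 2c/3$. For $1\le j\le k-1$ put
\[
 V_j=A_j\otc A_{k-2}\ot C\ot B,\qquad
 \rho_j=\frac{\dim V_j}{D},\qquad \rho_j'=\frac{c-d}{d}\,\rho_j .
\]
Let $\Delta_j$ be the sum of $\dim F-1$ over the factors $F$ of $V_j$. We write
$g\sim g'$ for $g=g'(1+O(n^{-1/4}))$.

Fix $m'\in\{0,m\}$. By \emph{frames} for $V_j$ we mean $m'$ vectors in $C$ and $m$
vectors in each other factor, not necessarily independent. Their cross is the
cross of their spans. Let $\omega_j=m'm^{k-j}$, and let $\xi_j$ be the dimension
of the cross of independent frames. By \eqref{dimcross},
\begin{equation}\label{xi}
 \xi_j=a_j\omega_{j+1}+m(\xi_{j+1}-\omega_{j+1})\qquad(j\le k-2).
\end{equation}

For $j\le k-2$, a \emph{system of type $(r,r')$} in $V_j$ consists of tame
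configurations $Z,Z'$ for $V_j$ with $|Z|=r$ and $|Z'|=r'$. A \emph{framed} system
also includes frames, with cross $X$; otherwise we put $X=0$. A grid $Y$
\emph{completes} the system if
\[
 U(Z)+U_{k-1}(Z')+X+\langle Y\rangle=V_j .
\]
Note that $U_{k-1}(Z')$ does not involve the vectors of $Z'$ in $C$. We set those
vectors equal to zero.

Let $\theta=1$ if $j<k-2$, and $\theta=2$ if $j=k-2$. Partitioning the basis, write
$A_j=\bigoplus_{x\ge1}H_x$, with $q=\lfloor a_j/\theta\rfloor$ \emph{ordinary}
summands of dimension $\theta$ and, if $\theta q<a_j$, one \emph{short} summand of
dimension $1$. Put $\theta_x=\dim H_x$, and call $H_x\ot V_{j+1}$ a \emph{slab}. In
the framed case we declare $m$ ordinary slabs \emph{special}, and put
\[
 \chi_x=\begin{cases}
 \theta_x\omega_{j+1}+\xi_{j+1}-\omega_{j+1}&\text{for special slabs},\\
 \theta_x\omega_{j+1}&\text{for the others}.
 \end{cases}
\]
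Then $\sum\chi_x=\xi_j$ by \eqref{xi}. In the unframed case put $\chi_x=0$.

\begin{lemma}\label{glue}
Let $1\le j\le k-2$. Assign to each ordinary slab even integers
$s_x\sim\theta\rho_{j+1}$ and $f_x\sim\theta\rho'_{j+1}$, using $O(1)$ different
pairs. Assign to the short slab, if present, $s_x=0$ and an integer $f_x\ge0$ with
$0<b-f_x\asymp n$. Let $r=r_0+\sum s_x$, where $0\le r_0\le n$, and put
\[
 \delta_x=\theta_x(\dim V_{j+1}-r)-s_x\Delta_{j+1}-f_xd-\chi_x .
\]
Then, in both the framed and the unframed case, $V_j$ has a system of type
$(r,\sum f_x)$ completed by a grid with $\sum_x\max(\delta_x,0)$ elements.
\end{lemma}

\begin{proof}
We use descending induction on $j$. For an ordinary slab,
\begin{equation}\label{density}
 \theta r+s_x\Delta_{j+1}+f_xd+\chi_x\ \sim\
 \theta\dim V_{j+1}\Bigl(1-\frac1D\sum_{i<j}(a_i-1)\Bigr),
\end{equation}
because $a_j+\Delta_{j+1}+c-d=D-\sum_{i<j}(a_i-1)$. For $j\ge2$ the lemma therefore
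has the following consequence.
\begin{itemize}
\item[$(*)_j$] If $r\sim\rho_j$ and $r'\sim\rho_j'$ are even, then $V_j$ has a
framed system of type $(r,r')$ completed by a grid with
$\dim V_j-r(\Delta_j+1)-r'd-\xi_j$ elements. The same holds without frames if
$\xi_j$ is omitted.
\end{itemize}
To see this, divide $r$ and $r'$ among the ordinary slabs in even parts that are as
equal as possible. Give nothing to the short slab, and take $r_0=0$. All
$\delta_x$ are positive: use \eqref{density} for ordinary slabs, and
$r\sim(a_j/D)\dim V_{j+1}$ for the short one. Their sum is the stated number.

\smallskip\noindent\emph{Step 1: a single slab.}
Let $e_x$ be the first basis vector of $H_x$. The frame in $A_j$ will consist of
the $e_x$ of the special slabs. Given frames for $V_{j+1}$, let $W^0$ be the tensor
product of their spans and $X'$ their cross. The part $X_x$ of $X$ in the slab $x$
is $H_x\ot W^0+e_x\ot X'$ if the slab is special, and $H_x\ot W^0$ if not. In the
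unframed case $X_x=0$.

For each $x$ we find configurations $Z_x,Z_x'$ for the slab, with $s_x$ and $f_x$
points, a grid $Y_x$ in $V_{j+1}$, and in the framed case frames for $V_{j+1}$, such
that
\begin{equation}\label{slab}
\begin{gathered}
 U(Z_x)+U_{k-1}(Z_x')+X_x+H_x\ot\langle Y_x\rangle=H_x\ot V_{j+1},\\
 |Y_x|=r-s_x+\delta_x/\theta_x .
\end{gathered}
\end{equation}
For the moment the frames may depend on $x$. The required size of $Y_x$ is
$\asymp n^{k-j}$, by \eqref{density} and the assumption on the short slab.

A non-special slab in the framed case reduces to the unframed case. Indeed, a grid
of size $\asymp n^{k-j}$ contains a product family whose lists all have length at
least $n/\tO(1)\ge m$. Take the frames from these lists, and delete their
$\omega_{j+1}$ products from the grid.

If $j<k-2$, apply $(*)_{j+1}$ with type $(s_x,f_x)$, and give every point the first
vector $e_x$. For the short slab, take the points $(e_x,0,\beta_y)$, $y\le f_x$, as
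$Z'_x$. Here and below $(\gamma_z)$ and $(\beta_y)$ are the bases of $C$ and $B$.
The grid then consists of the $\gamma_z\ot\beta_y$ with $y>f_x$.

It remains to treat $H_x=\langle e,e'\rangle$, where $e=e_x$ and $V_{j+1}=C\ot B$.
Write $s=s_x$, $f=f_x$. We treat a special slab; for the unframed case replace $m$
and $m'$ by $0$. Take the frames $\gamma_1,\dots,\gamma_{m'}$ and
$\beta_1,\dots,\beta_m$, and put
\[
 Z_x=(e+ye',\gamma_{m'+y},\beta_{m+y})_{1\le y\le s},\qquad
 Z_x'=(e+ye',0,\beta_{m+y})_{s<y\le s+f}.
\]
Let $y_0=m+s+f$ and $z_0=m'+s$; both are even. Since $y_0\sim2bc/D$,
$z_0\sim2bd/D$ and $D\ge2c+b-2$, we have $2m\le y_0\le b$ and $2m\le z_0\le d$.

The space $U(Z_x)+U_{k-1}(Z'_x)+X_x$ contains $u_y\ot C\ot\beta_y$ for $y\le y_0$
and $u'_z\ot\gamma_z\ot B$ for $z\le z_0$, where
\[
 u_y=e+\max(y-m,0)e',\qquad u'_z=e+\max(z-m',0)e' .
\]
It contains all of $H_x\ot\gamma_z\ot\beta_y$ when $y\le y_0$ and $z\le z_0$. For
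either $u_y,u'_z$ are independent, or $y\le m$ and $z\le m'$ and we use $X_x$, or
$y-m=z-m'>0$ and we use $U(Z_x)$. Let $Y_x$ consist of
\[
\begin{array}{ll}
 \gamma_z\ot\beta_y&(z>z_0,\ y>y_0),\\
 \gamma_z\ot(\beta_y+\beta_{y+y_0/2})&(z>z_0,\ y\le y_0/2),\\
 (\gamma_z+\gamma_{z+z_0/2})\ot\beta_y&(z\le z_0/2,\ y>y_0).
\end{array}
\]
The vectors $u_y,u_{y+y_0/2}$ are independent, as are $u'_z,u'_{z+z_0/2}$. So
adding $H_x\ot\langle Y_x\rangle$ fills the slab. Moreover
$2|Y_x|=2bd-y_0d-z_0b$. This agrees with \eqref{slab}, since
$\Delta_{k-1}=b+d-2$ and $\chi_x=md+m'b$.

\smallskip\noindent\emph{Step 2: all slabs together.}
Number the slabs so that those with identical data are consecutive. They form
$O(1)$ \emph{runs}, and within a run we use the same solution of \eqref{slab}.
Stack the index sets of the $Z_x$ as the rows $x_j=x$ of a region $P$, and add a row
$x_j=0$ with $r_0$ cells. Stack the $Z'_x$ in the same way to obtain a tame
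configuration $Z'$. The first vector $v_j$ of $Z$ is taken from $Z_x$ on row $x$,
and is zero on row $0$. We must choose $w=(v_{j+1},\dots,v_k)$ on $P$. Let $\psi$ be
the choice given by $Z_x$ on each row $x$ and by zero on row $0$.

Consider a run $x_-\le x\le x_+$. By Lemma~\ref{slide}, a slide matches
$\min(r-s_x,|Y_x|)$ cells of $P$ outside row $x_+$ with elements of $Y_x$, so that
the unmatched elements form a grid $Y_x'$. Let $\phi$ assign to a matched cell the
factors of its partner, and zero to the other cells. Let $\phi'$ be obtained by
shifting $\phi$ from the rows $x_-,\dots,x_+-1$ to the rows $x_-+1,\dots,x_+$, and
extending by zero.

For $x$ in this run, let $w^{(x)}$ equal $\psi$ on row $x$, $\phi'$ on rows
$x+1,\dots,x_+$, and $\phi$ elsewhere. For $w=w^{(x)}$, row $x$ of $Z$ is $Z_x$,
and every matched element of $Y_x$ occurs in another row. Thus $U_j(Z)$ contains
$H_x\ot y$ for all matched $y$. With the frames of \eqref{slab}, we get
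\begin{equation}\label{open}
 U(Z|_{\text{row }x})+H_x\ot\langle v_{j+1}\otc v_k\rangle
 +U_{k-1}(Z_x')+X_x+H_x\ot\langle Y_x'\rangle=H_x\ot V_{j+1}.
\end{equation}
Here the first term is computed inside the slab, and the span in the second term
is over all cells of $P$.

Let $\phi_1,\phi_2,\dots$ be the $O(1)$ functions $\psi,\phi,\phi'$ arising from all
the runs. Every $w^{(x)}$ lies in the vector space of functions
$\sum_t\eta_t(x_j)\phi_t$, with arbitrary scalar functions $\eta_t$. Every member of
this space gives a tame $Z$. For each $x$, \eqref{open} is a nonempty Zariski open
condition on such a function together with frames for $V_{j+1}$. A general choice
therefore satisfies all these conditions at once.

Finally, for each run, tensor $Y_x'$ with the basis vectors of $A_j$ belonging to
that run. Together these form a grid that completes the system. It has
$\sum\theta_x|Y_x'|=\sum\max(\delta_x,0)$ elements.
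\end{proof}

\subsection{Choice of the integers}
We now take $j=1$. Rounding up in every slab would waste $\asymp n$ points. To avoid
this we split $A_{k-1}$ into two parts with suitable dimensions. Put
$\ell(s,f)=s\Delta_2+fd$.

\begin{lemma}\label{lattice}
One can write $c=d_1+d_2$, with $c/3\le d_1,d_2\le2c/3$, so that for both $d=d_1$
and $d=d_2$ there are two independent vectors in $\BZ^2$ of length $O(n/\nu)$ on
which $\ell$ is $O(\nu)$.
\end{lemma}

\begin{proof}
Write $\Delta_2=M+d$, where $M\asymp n$ does not depend on $d$. With $g=s+f$ we have
$\ell=sM+gd$. The pairs $(s,\ell)$ form a lattice of covolume $d\asymp n$. By
Minkowski's second theorem, it suffices that for a fixed $\epsilon>0$ this lattice
have no nonzero vector with $|s|\le\epsilon n/\nu$ and $|\ell|\le\epsilon\nu$.

Such a vector has $0<|g|\le G=O(\epsilon n/\nu)$ and $gd\equiv\ell\pmod M$. For given
$g$, at most $2\epsilon\nu+\gcd(g,M)$ residues $d$ modulo $M$ satisfy such a
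congruence. Also $\sum_{g=1}^G\gcd(g,M)\le G\tau(M)=o(n)$, where
$\tau(M)=n^{o(1)}$ is the number of divisors of $M$. So only
$O(\epsilon^2n)+o(n)$ values of $d$ fail. For small $\epsilon$ we can choose $d_1$
so that neither $d_1$ nor $c-d_1$ fails.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cheap}]
Split $A_{k-1}=C_1\oplus C_2$ along the basis, with $\dim C_i=d_i$. Put $E=m^k/n$,
so that $\nu\le m\le E\le n^{7/8}$. For a large constant $K_0$ put
\[
 r_1=\lceil\rho d_1/c+K_0E\rceil-m^{k-1},\qquad r_2=\lceil\rho d_2/c+K_0E\rceil .
\]
Let $C$ be $C_1$ or $C_2$. Then $\rho_1=\rho d/c$, $\rho_1'=\rho-\rho_1$, and
$\ell(\rho_1,\rho_1')=a_1(\dim V_2-\rho_1)$. If there is a short slab, which happens
only for $k=3$, put $f_0=(\dim V_2-\rho_1)/d=b(1-a_1/D)$ and give that slab
$f_x=\lceil f_0\rceil$. Otherwise put $f_0=0$. The vector
$p^*=q^{-1}(\rho_1,\rho_1'-f_0)$ satisfies
\[
 \ell(p^*)=\theta(\dim V_2-\rho_1).
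\]

The doubles of the two vectors of Lemma~\ref{lattice} generate a lattice. The vector
$p^*$ is a convex combination of the four vertices of one of its cells. Assign these
vertices, as pairs $(s_x,f_x)$, to $q-1$ ordinary slabs, with multiplicities within
$1$ of $q-1$ times their weights. Let $p'$ be $qp^*$ minus the sum of the assigned
pairs. Then $p'-p^*$ has length $O(n/\nu)$ and $\ell(p'-p^*)=O(\nu)$. Assign to the
last ordinary slab the vector $p'$ with its coordinates rounded up to even integers.
Now
\[
 \sum s_x=\rho_1+O(1),\qquad\sum f_x=\rho_1'+O(1),
\]
and $\ell(s_x,f_x)\ge\ell(p^*)-O(\nu)$ for every ordinary slab.

For $C=C_1$ take $m'=m$ and $r=r_1$. Here $\omega_2=m^{k-1}$ and
$\xi_2-\omega_2=m^{k-2}(\Delta_2-(k-1)(m-1))$. In each special slab decrease $s_x$ by
the largest even integer $\sigma$ with $\sigma\Delta_2\le\xi_2-\omega_2$. The total
decrease is $m\sigma=m^{k-1}-O(E)$.

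For $C=C_2$ take $m'=0$ and $r=r_2$. Here $\omega_2=0$ and $\xi_2=m^{k-2}d$. In each
special slab decrease $f_x$ by $m^{k-2}$.

In both cases $\delta_x\le-K_0E+O(\nu)$ for all $x$. For large $K_0$ we thus have
$\delta_x\le0$ and $0\le r-\sum s_x\le n$, and $\sum f_x\le r_{3-i}$ when $C=C_i$.
Apply Lemma~\ref{glue}, and pad $Z'$ with zero points. For $i=1,2$ we obtain a framed
system $Z^{(i)},Z'^{(i)}$ of type $(r_i,r_{3-i})$ in
$V^{(i)}=A_1\otc A_{k-2}\ot C_i\ot B$ that is completed by the empty grid.

Consider triples consisting of a configuration $W_1$ of $r_1$ points for $V^{(1)}$, a
configuration $W_2$ of $r_2$ points for $V^{(2)}$, and $m$ vectors in each factor of
$V^{(1)}$. Let $X\subset V$ be the cross of these vectors. It is the direct sum of
their cross $X^{(1)}$ in $V^{(1)}$ and their cross $X^{(2)}$, with $m'=0$, in
$V^{(2)}$. The two conditions
\[
 U(W_i)+U_{k-1}(W_{3-i})+X^{(i)}=V^{(i)}\qquad(i=1,2),
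\]
each computed in $V^{(i)}$, are Zariski open. Together they give
$U(W_1\cup W_2)+X=V$. The first holds for $(W_1,W_2)=(Z^{(1)},Z'^{(1)})$ and the
second for $(Z'^{(2)},Z^{(2)})$, each with its frames. Identify the corresponding
index regions by Lemma~\ref{slide}. A general point of the line joining the two
triples satisfies both conditions, and its configurations are tame. Perturb the
frames to make them independent, and put $Z=W_1\cup W_2$. Then
$|Z|+m^{k-1}=\rho+O(E)$, and Lemma~\ref{cost} bounds the cost of $\Sigma(Z)$.
\end{proof}

\section{Cancelling a tensor of small cost}\label{transfer}

We prove Proposition~\ref{cancel} by replacing the cross $X$ with $m^{k-1}+O(m)$
points. To leading order, their tangent spaces span $X$. Their lower order terms
carry out the computation of $\Sigma(Z)$, starting from the fibres of $T$. In this
section implied constants depend only on $k$.

Let $A_i^0$ be the subspaces defining $X$, and let $V^0=A_1^0\otc A_k^0$. Until
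\S\ref{return} we work in the external direct sums $\hat A_i=A_i^0\oplus A_i$. We
build a sequence of configurations as in Proposition~\ref{chain}, and write $U$ for
the sum of the spaces $U(\cdot)$ of those built so far.

\subsection{The first two configurations}
Split each $A_i^0$ into halves $A_{i,0}\oplus A_{i,1}$. Consider the $2^{k-2}$ words
$\epsilon\in\{0,1\}^k$ with
$\epsilon_1\equiv\epsilon_2\equiv\epsilon_3+\dots+\epsilon_k\pmod2$. Let $Z_0$ be the
union, over these words, of the configurations of Lemma~\ref{cross} for the
subspaces $A_{i,\epsilon_i}$. Then $\Sigma(Z_0)=0$ and $|Z_0|\le m^{k-1}/2+O(m)$.

Every word differs in at most one place from one of ours, so $V^0\subset U(Z_0)$. No
two of ours differ in exactly one place. Hence $U_i(Z_0)=\hat A_i\ot F_i$, where
$F_i$ is the sum of half of the $2^{k-1}$ blocks of $\bigotimes_{j\ne i}A_j^0$.

A \emph{vertex} is a symbol for a vector in one of the $A_i^0$. Its value will be
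chosen in \S\ref{values}; until then everything holds for all values. A vertex is
\emph{new} if it has not been mentioned before. Our points will have the form
$(x_1+u_1,\dots,x_k+u_k)$, with vertices $x_i$ and vectors $u_i\in A_i$.

Let $I\subset\{1,\dots,k\}$, let $u_i\in A_i$ for $i\in I$, and let
$x=(x_j)_{j\notin I}$ be vertices. Write $[u_I,x]$ for the tensor product of these
$k$ vectors. An \emph{$I$-point over $x$} has entries $y_i+u_i$ for $i\in I$, with
new vertices $y_i$, and entries $x_j$ for $j\notin I$. The product of its entries is
$[u_I,x]$ plus \emph{lower terms} $[u_J,\cdot\,]$ with $J\subsetneq I$. When
$I=\{i\}$ we call the point a \emph{carrier} of $u_i$.

Choose vertices $x_{i,1},\dots,x_{i,\mu}$ in each factor, called \emph{hubs}. Let
$Z_1$ consist, for all $i$ and $h$, of a carrier of $T_i(h)$ over
$(x_{j,h_j})_{j\ne i}$.

From now on we append one point at a time, and only when the product of its entries
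lies in $U$. First, for each basis vector of $A_i$ that is not a fibre, append a
carrier over a tuple of hubs, using different tuples for different vectors. This is
allowed because of $U_i(Z_1)$. We call these at most $k\mu$ points \emph{spare}. Every
basis vector now has a carrier.

\subsection{Carrying out the computation}

\begin{lemma}\label{gate}
Suppose that each $u_i$, $i\in I$, has a carrier. For any vertices
$x=(x_j)_{j\notin I}$, one can achieve $[u_I,x]\in U$ by appending $O(1)$ points.
\end{lemma}

\begin{proof}
We use induction on $|I|$. For $I=\emptyset$ use $V^0\subset U$. By induction we can
put lower terms into $U$ whenever we need them. This gives two moves.
\begin{itemize}
\item[(a)] If $[u_I,z]\in U$, we can append an $I$-point over $z$.
\item[(b)] If an $I$-point over $z$ is present and $z'$ differs from $z$ only in the
place $j$, we can achieve $[u_I,z']\in U$. Indeed, $U$ contains the product of the
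entries of that point with its $j$-th entry replaced by any vector.
\end{itemize}
Alternating (b) and (a) lets us \emph{walk} from one tuple to another. We always
change the places in increasing order.

Let $I=\{i\}$. Walk from the current carrier of $u_i$ to a tuple of new vertices. The
point appended over this tuple becomes the current carrier. Then walk on to $x$,
omitting the last move (a).

Let $|I|\ge2$, choose $j\in I$, and put $I'=I\setminus\{j\}$. By induction, append an
$I'$-point over a tuple $z$ of new vertices. Replace its $j$-th entry by $u_j$. The
resulting product lies in $U$ and equals $[u_I,z']$ plus lower terms, where $z'$ is
$z$ without $z_j$. So we can achieve $[u_I,z']\in U$. If $|I|<k$, apply (a) and walk
to $x$, again omitting the last move (a).
\end{proof}

Now follow the lists that bound the cost of $\Sigma(Z)$. Suppose that $u\in A_i$ is a
linear combination of earlier vectors $u',u''$. Take a tuple $z$ of new vertices,
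achieve $[u',z],[u'',z]\in U$, and append a carrier of $u$ over $z$. When all listed
vectors have carriers, apply Lemma~\ref{gate} with $I=\{1,\dots,k\}$ to each product
occurring in $\Sigma(Z)$. After these $O(N)$ \emph{operations},
\begin{equation}\label{computed}
 \Sigma(Z)\in U .
\end{equation}

Let $\mathcal P$ consist of $Z_1$ and all appended points other than the spare ones.
Then $t:=|\mathcal P|=O(N)$, and $\mathcal P$ has the following properties.
\begin{itemize}
\item[(i)] Two points of $\mathcal P$ share at most $k-2$ vertices.
\item[(ii)] A vertex that is not a hub lies in $O(1)$ points.
\item[(iii)] A set of $l$ hubs, $1\le l\le k-1$, lies in $O(\mu^{k-1-l})$ points.
\end{itemize}
For (i), order the points by the moment at which their new vertices $y_i$ are named.
The claim is clear within $Z_1$. An $I$-point with $|I|\ge2$ has two vertices that
occur in no earlier point. A later carrier has one such vertex, so we must check that
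its other $k-1$ vertices do not occur together in an earlier point. If it is part of
a walk, they include a vertex created for that walk, and the stages of the walk are
distinct. Otherwise they form a tuple that has so far served only as the destination
of walks, and no point was appended over it.

For (ii) and (iii), each operation appends $O(1)$ points. The only older vertices it
uses belong to the carriers from which walks start, and each carrier starts at most
one walk. In particular, hubs occur only in $Z_1$, in the spare points, and in the
walks starting from these.

\subsection{Values of the vertices}\label{values}
The \emph{$i$-th face} of a point with vertices $x_1,\dots,x_k$ is
$\bigotimes_{j\ne i}x_j$.

\begin{lemma}\label{faces}
If $K$ is large, then for general values of the vertices and every $i$, the $i$-th
faces of the points of $\mathcal P$ are linearly independent modulo $F_i$.
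\end{lemma}

\begin{proof}
It suffices to find suitable values for one $i$ at a time. Choose a block of
$\bigotimes_{j\ne i}A_j^0$ outside $F_i$, and a basis in each of its factors. Give the
hubs distinct basis vectors. Give each other vertex, independently and uniformly, one
of the remaining $m/2-\mu\ge m/4$ basis vectors of its factor. It is enough that no
two faces receive the same value.

Two faces can receive the same value only if they involve the same hubs. By (i),
they do not involve exactly the same vertices. Fix a face involving $l\le k-2$ hubs.
By (ii) it shares a non-hub vertex with $O(1)$ other faces, and it coincides with each
of these with probability at most $4/m$. It coincides with any other face with
probability at most $(4/m)^{k-1-l}$. There are at most $t$ candidates if $l=0$, and
$O(\mu^{k-1-l})$ if $l\ge1$, by (iii).

Fix a possible coincidence. By (ii), the probabilities of all coincidences sharing a
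random variable with it, itself included, have sum $O(\mu/m+t/m^{k-1})$. For large
$K$ this sum is at most $1/8$. Under this condition the asymmetric Lov\'asz local
lemma \cite[Ch.~19]{MR} says that, with positive probability, no coincidence occurs.
\end{proof}

Fix such values. Append $m^{k-1}/2-t$ general points of
$A_1^0\times\dots\times A_k^0$, which is allowed since $V^0\subset U$. For each $i$,
the $i$-th faces of all our points, including those of $Z_0$, now span
$\bigotimes_{j\ne i}A_j^0$. We have used at most $m^{k-1}+O(m)$ points.

\subsection{Proof of Proposition~\ref{cancel}}\label{return}
For $M>0$, apply to all our points the maps $\hat A_i\to A_i$, $x+u\mapsto Mx+u$.
These maps are the identity on $A_i$. They preserve \eqref{computed}, the inclusion
$V^0\subset U(Z_0)$, the equation $\Sigma(Z_0)=0$, and the condition under which each
point was appended.

Dividing all entries by $M$ does not change $U$. After this division the points
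converge, as $M\to\infty$, to their components in the $A_i^0$. By \S\ref{values} the
limiting configuration has $U=X$. Since $X+U(Z)=V$, we have $U+U(Z)=V$ for large $M$.
Fix such an $M$, and append $Z$ as the last configuration. By
Proposition~\ref{chain}, the sum $S$ of the image of $Z_1$ has a neighbourhood
$\Omega$ such that all tensors in $\Omega+V^0$ have rank at most
$|Z|+m^{k-1}+O(m)$.

Define $g_i\colon A_i\to A_i$ by
\[
 g_i(v)=\epsilon v+M\sum_{l=1}^\mu\alpha_{i,l}(v)\,x_{i,l}.
\]
This map is invertible for small $\epsilon\ne0$. Expanding in $\epsilon$ gives
\[
 (g_1\otc g_k)T=T^0+\epsilon T^1+O(\epsilon^2),\qquad
 T^1=M^{k-1}\sum_{i,h}\bigl[T_i(h),(x_{j,h_j})_{j\ne i}\bigr],
\]
with $T^0\in V^0$. By the definition of $Z_1$, we have $T^1\equiv S\pmod{V^0}$.
Hence $\epsilon^{-1}(g_1\otc g_k)T\in\Omega+V^0$ for small $\epsilon\ne0$. This
tensor has the same rank as $T$.\qed

\section{Proof of Proposition~\ref{span}}\label{fibres}

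Let $S$ be a complex tensor of order $p\ge2$. Its \emph{geometric rank} \cite{KMZ} is
the codimension of the variety of tuples of covectors
$(\beta_1,\dots,\beta_{p-1})$ with $S(\beta_1,\dots,\beta_{p-1},\cdot)=0$. Its
\emph{partition rank} is the least number of summands in an expression
$S=\sum S'\ot S''$, where each summand uses some partition of the factors into two
nonempty sets. We need the following theorem of Cohen and Moshkovitz, which is
trivial for $p=2$.

\begin{theorem}[\cite{CM}]\label{CM}
Over $\BC$, the partition rank is at most a constant depending only on $p$ times the
geometric rank.
\end{theorem}

\begin{lemma}\label{codim}
Let $S$ have order $p$ and geometric rank $g$. Consider all choices of $L$ covectors
in each factor. The choices for which all $L^p$ values of $S$ vanish have codimension
at least $\min(L^p,\,g-L^{p-1})$.
\end{lemma}

\begin{proof}
The covectors in the first $p-1$ factors give $L^{p-1}$ vectors $S(h)$ in the last
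factor. Fix coefficients $c_h$ with some $c_{h_0}\ne0$. The equation
$\sum c_hS(h)=0$ defines a cone. Its codimension is at least that of its intersection
with any linear subspace, measured in that subspace. Setting to zero all covectors
not involved in $h_0$ shows that this codimension is at least $g$. Letting $(c_h)$
vary, we see that the $S(h)$ are dependent only in codimension at least $g-L^{p-1}$.
Where they are independent, vanishing imposes $L^p$ independent linear conditions on
the covectors in the last factor.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{span}]
The conclusion is a Zariski open condition on the covectors. So it suffices to treat
one $i$, and to find complex covectors. Put $L=\lceil\nu\rceil$, and let $\bar\rho$
be the parameter count with $a_i$ replaced by $a_i-L$. Then
\[
 \rho-\bar\rho=\frac{L(D-a_i)}{D(D-L)}\prod_{j\ne i}a_j\ \ge\ 2\delta Ln^{k-2}
\]
for a constant $\delta>0$. Call $\alpha\in A_i^*$ \emph{light} if
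$\rk(T(\alpha))\le\delta n^{k-2}$. Suppose that there are $L$ independent light
covectors. Decompose the corresponding slices separately, and apply
Corollary~\ref{crude}, with a larger $\lambda$, to the remaining tensor. This gives
\[
 \rk(T)\le\bar\rho+\tO(n)+\delta Ln^{k-2}\le\rho,
\]
contrary to the hypothesis. Hence the span of the light covectors has a complement
$E\subset A_i^*$ with $\dim E>a_i-L$.

Let $\alpha$ be a nonzero element of $E_\BC=E\ot_\F\BC$. The complex rank of
$T(\alpha)$ exceeds $2^{-k}\delta n^{k-2}$. This is clear if $\F=\BC$. If $\F=\BR$,
the real and imaginary parts of $\alpha$ would otherwise both be light. A tensor of
order $k-1$ and partition rank one has rank at most $(\lambda n)^{k-3}$. By
Theorem~\ref{CM}, $T(\alpha)$ therefore has geometric rank at least $2\delta'n$, for a
constant $0<\delta'\le1$. As $L^{k-1}\ge n$ and $L^{k-2}=o(n)$, the codimension in
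Lemma~\ref{codim} is at least $\delta'n$.

Put $\mu=L\lceil\lambda/\delta'\rceil$, and divide the covectors in each factor into
groups of $L$. Apply the lemma to the first groups of all factors, then to the second
groups, and so on. These conditions involve disjoint sets of variables. So the choices
for which a given $\alpha$ annihilates every $T_i(h)$ have codimension at least
$\lambda n>\dim\mathbb PE_\BC$. For a general choice, no nonzero element of $E_\BC$
annihilates all the fibres. Their span then has dimension at least
$\dim E>a_i-\mu$.
\end{proof}

\end{document}
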